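# Vojta's inequality and the geometric Bombieri–Lang conjecture for varieties with a big local system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Vojta's abc inequality over complex function fields for every variety carrying a big complex local system. The inequality holds for all algebraic points, uniformly in families, with an error term linear in the genus. The geometric Bombieri–Lang and Lang–Vojta conjectures follow for these varieties. They include all ramified covers of semiabelian varieties, with no condition on the trace.

## 1. Introduction

Let $K$ be the function field of a complex curve. In its height form [Xie], the geometric Bombieri–Lang conjecture says that on a projective variety of general type over $K$, the $K$-points outside some proper closed subset have bounded height. The conjectures of Lang and Vojta predict much more: a bound for all algebraic points that is linear in the genus, valid also for open varieties, and implied by an inequality of abc type.

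### Previous results

The classical cases of the Bombieri–Lang statement are curves (Manin, Grauert), subvarieties of abelian varieties (Raynaud, Buium, Hrushovski), and varieties with ample cotangent bundle (Noguchi, Martin-Deschamps). See the survey [Xie]. The best further results known to us are these.

* Xie and Yuan proved the conjecture for varieties finite over an abelian variety, assuming hyperbolicity [XY1] or trivial trace [XY2]. Gao [G1] removed both assumptions. He then proved Vojta's abc conjecture for rational points on abelian varieties [G2]. These results concern points over one fixed function field.
* Algebraic tori and their ramified covers were treated by Corvaja–Zannier [CZ], Guo–Nguyen–Sun–Wang [GNSW] and Gasbarri–Guo–Wang [GGW].
* For curves, McQuillan and Yamanoi proved Vojta's conjecture for points of bounded degree. For *constant* projective varieties of general type and maximal Albanese dimension, Yamanoi [Y3] proved the bound linear in the genus.
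* For varieties with a big *reductive* local system, the analogue of Bombieri–Lang for entire curves is known [Y2, CDY].

The preprint arXiv:2612.13015, which concerns number fields, reports an announcement by Alpöge of a proof of Vojta's conjecture. We have not seen that proof and use nothing from it.

### New results

Let $\pi:\mathcal X\to\mathcal S$ be a surjective morphism, with connected fibres, of smooth complex projective varieties. Let $\mathcal B+\mathcal D$ be a reduced simple normal crossing (snc) divisor on $\mathcal X$. Our hypothesis is:

**(★)** For some dense Zariski open $\mathcal S^\circ\subset\mathcal S$, there is a complex local system on $\mathcal U=\pi^{-1}(\mathcal S^\circ)\setminus\mathcal B$ that is *big on the fibres*.

This means that it has infinite monodromy on the normalization of every positive-dimensional closed subvariety of a fibre that passes through a very general point of $\mathcal U$. We do not assume that it is semisimple.

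**Theorem A.** *Assume (★). Let $H$ and $H_{\mathcal S}$ be ample on $\mathcal X$ and $\mathcal S$. For every $\varepsilon>0$ there are a constant $c$ and a closed subset $Z\subsetneq\mathcal X$ with the following property. For every smooth projective curve $C$ and every $f:C\to\mathcal X$ with $f(C)\not\subset Z$,*
$$\deg f^*(K_{\mathcal X}+\mathcal B+\mathcal D)\le \#f^{-1}(\mathcal D)+\varepsilon\deg f^*H+c\,\delta(f),$$
*where*
$$\delta(f)=1+g(C)+\#f^{-1}(\mathcal B)+\deg(\pi f)^*H_{\mathcal S}.$$

Points are counted without multiplicity. The base $\mathcal S$ has arbitrary dimension, so the inequality is uniform in families, with linear dependence on the height of the member of the family.

Now let $\mathcal S$ be a curve with function field $K$, and let $(X,B,D)$ be the generic fibre. A point $x\in X(\overline K)$ gives a map $f:C_x\to\mathcal X$ from the curve with function field $K(x)$. Put
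$$d(x)=\frac{g(C_x)}{[K(x):K]},\qquad N^{(1)}_D(x)=\frac{\#f^{-1}(\mathcal D)}{[K(x):K]},$$
and let $h$ be an ample height.

**Corollary B.** *Assume (★).*

1. *(Vojta.) For every $\varepsilon>0$ there is $c$ such that all $x\in X(\overline K)$ outside a proper closed subset satisfy*
$$h_{K_X+B+D}(x)\le N^{(1)}_D(x)+\varepsilon h(x)+c\,\big(1+d(x)+N^{(1)}_B(x)\big).$$
*For $B=0$ this contains Vojta's abc conjecture for rational points on $(X,D)$.*
2. *(Lang–Vojta.) If $K_X+B$ is big, then $h(x)\le c\,(1+d(x)+N^{(1)}_B(x))$ outside a proper closed subset.*
3. *(Bombieri–Lang.) If $B=0$ and $X$ is of general type, there is one dense open $U\subset X$ such that $U(K')$ has bounded height for every finite $K'/K$.*

One can also identify the exceptional set. Let $\mathrm{Sp}(X)$ be the Zariski closure of the union of the images of nonconstant rational maps from abelian varieties to $X_{\overline K}$. A local system is *large* if it has infinite monodromy on the normalization of every positive-dimensional closed subvariety.

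**Theorem C.** *Let $X$ be a projective variety over $K$, possibly singular. Suppose that a projective model of $X$ over some $\mathcal S^\circ$ carries a complex local system that is large on very general fibres. Then there is $c$ such that*
$$h(x)\le c\,(1+d(x))\qquad\text{for all }x\in (X\setminus\mathrm{Sp}(X))(\overline K).$$

**Examples.** A semiabelian variety over $K$ spreads out to a semiabelian scheme $\mathcal G\to\mathcal S^\circ$ of constant toric rank. The groups
$$\{(n,w)\in\mathbb Z\times\operatorname{Lie}\mathcal G_s:\ \exp w=ng\},\qquad g\in\mathcal G_s,$$
form a local system on $\mathcal G$. It is faithful on $\pi_1(\mathcal G_s)$, hence large on the fibres. So (★) holds whenever $X\setminus B$ has a morphism to a semiabelian variety that is generically finite onto its image. Likewise Theorem C applies to every $X$ finite over an abelian variety. It extends the height bounds of [XY2, G1] to all algebraic points.

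Hypothesis (★) also holds when $X\setminus B$ has a generically finite period map, and when it is constant with a big representation of its fundamental group. It is stable under products and generically finite covers.

We do not obtain the coefficient of $d(x)$ that Vojta conjectures for points of bounded degree. We also need the local system on the total space $\mathcal U$, not just on one fibre. This is used only in §7.

### Method and credit

An ultraproduct turns a family of counterexamples into one point over a differential field $\mathcal K$. The functions of comparatively small degree form an algebraically closed subfield $F$. Points of abelian varieties then satisfy everywhere regular differential equations over $F$, and these control how the points meet divisors (§§3–5). We deduce strong restrictions on fundamental groups (§§6–8).

The differential equations go back to Manin and Buium, and the jet argument of Lemma 4.2 to Pillay–Ziegler [PZ]. The auxiliary function in §3 is in the spirit of Stepanov and of [Y1, CZ]. Tangency to the branch divisor is exploited in [CZ, G1]. Section 7 follows the strategy of [Y2, CDY]. Section 8 is close to the two-step nilpotency theorems of [CDHP, JL].

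## 2. Small functions

Fix a set $I$ with an ultrafilter, smooth connected projective complex curves $C_i$, and numbers $T_i>0$, for $i\in I$. Write $a_i=o(T)$ or $a_i=O(T)$ if the limit of $|a_i|/T_i$ along the ultrafilter is zero or finite, respectively. Assume
$$1+g(C_i)=o(T).$$
Assertions are meant for almost all $i$, and we drop the index. The letter $v$ denotes a point of $C$ and its valuation, and $v^\pm=\max(0,\pm v)$.

**The fields.** In the ultraproduct of the fields $\mathbb C(C_i)$, the functions of degree $O(T)$ form a relatively algebraically closed subfield. Its finite extensions are the analogous fields for covers $C'_i\to C_i$ of fixed degree. Call such a cover *admissible* if it has $o(T)$ branch points. Then $g(C')=o(T)$.

Let $\mathcal K$ be the union of the admissible extensions in an algebraic closure. Any finitely many elements of $\mathcal K$ live on one admissible cover, to which we pass without comment. Degrees and cardinalities computed on a cover are divided by the degree of the cover.

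Let $F\subset\mathcal K$ be the subfield of functions of degree $o(T)$. It is algebraically closed. Indeed, a root of a monic separable polynomial over $F$ has degree $o(T)$, and it branches only at poles of the coefficients and zeros of the discriminant.

A set $\Sigma\subset C$ is *small* if $\#\Sigma=o(T)$. A function $\gamma:C\to\mathbb Z$ is *negligible* if $\sum_v|\gamma(v)|=o(T)$. We write $\lesssim$ and $\approx$ for inequality and equality up to a negligible function. Thus $v(a)\approx0$ for $a\in F^\times$. Conversely, if $v(a)\gtrsim0$ on all of $C$, then $a\in F$.

**The derivation.** By Riemann–Roch, choose a nonconstant $t$ of degree at most $g(C)+1$. Then $v(dt)$ is negligible. The derivation $\partial=d/dt$ preserves $\mathcal K$ and $F$. Its field of constants $\kappa$ is the ultrapower of $\mathbb C$, which is algebraically closed and contained in $F$.

If $v(a)\gtrsim 0$ on some set, then $v(\partial a)\gtrsim0$ there. Also $v(\partial a/a)\ge-1-v(dt)$. Hence, for fixed $k$,
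$$v(\partial^ka)\gtrsim v(a)\quad\text{on every small set.}\tag{2.1}$$

**Points.** Let $V$ be an irreducible quasi-projective variety over $F$, and let $x\in V(\mathcal K)$. We call $x$ *generic* if it lies over the generic point of $V$. In that case $b(x)\notin F$ for every nonconstant $b\in F(V)$.

Cover $V$ by finitely many affine charts $U_\alpha$, with generators $g_{\alpha j}$ of $\mathcal O(U_\alpha)$. For each $v$, choose among the charts containing $x$ one, $U_{\alpha(v)}$, that minimizes $\max_jv^-(g_{\alpha j}(x))$. Call $x$ *integral* if this minimum vanishes off a small set. Call $x$ *bounded* if the minimum is negligible.

Let $Y$ be a closed subscheme not containing $x$, with equations $h_{\alpha j}$ on $U_\alpha$. Put
$$\lambda_Y(v)=\min_jv^+\big(h_{\alpha(v)j}(x)\big).$$
Write $x^{-1}(Y)$ for the support of $\lambda_Y$. We say that $x$ *avoids* $Y$ if this set is small.

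We use the following standard facts about Weil functions and heights [Sil]. Their usual proofs involve finitely many polynomial identities. Here the coefficients lie in $F$, so the errors are negligible.

* Integrality and boundedness do not depend on the charts, and are preserved by morphisms. Points of projective varieties are bounded.
* A $\mathcal K$-point lying over an integral point under a proper morphism is integral. Integral points lift to $\mathcal K$-points along finite étale covers (Chevalley–Weil).
* The function $\lambda_Y$ is independent of choices, compatible with pullback, and additive in divisors. It takes intersections to minima. If $\operatorname{Supp}Y\subset\bigcup_j Y_j$, then $\lambda_Y\le c\sum_j\lambda_{Y_j}$ for some constant $c$. These statements hold off a small set when $x$ is integral, and up to negligible functions when $x$ is bounded.
* Let $V$ be projective, and let $L$ be a line bundle with local generators $e_\alpha$. For a rational section $s$ regular and nonzero at $x$, put $h_L(x)=\sum_vv((s/e_{\alpha(v)})(x))$. Up to $o(T)$, this is independent of choices, additive and functorial. It equals the usual degree when $(V,L)$ comes from $\mathbb C$. If $s_0,s_1\in H^0(L)$ do not vanish at $x$, then
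$$0\le\deg (s_1/s_0)(x)\le h_L(x)+o(T).\tag{2.2}$$

## 3. Solutions of regular differential equations

A *D-structure* on a variety $P$ over $F$ is a derivation $\xi$ of $\mathcal O_P$ extending $\partial$. A point $z$ with values in a differential extension of $F$ is *horizontal* if $\partial(g(z))=(\xi g)(z)$ for all $g$ regular at $z$. A closed subscheme is *invariant* if its ideal is stable under $\xi$. In characteristic zero, the reduced irreducible components of an invariant subscheme are invariant.

Call a generic integral point of a smooth variety *transverse* if:

1. it avoids every closed subset of codimension at least $2$;
2. for every reduced divisor $\Delta$, we have $\lambda_\Delta\le1$ off a small set.

**Lemma 3.1.** *A generic, integral, horizontal point $z$ of a smooth variety with a D-structure is transverse.*

*Proof.* We work in one affine chart $U$, of dimension $n$, and consider only those $v$ for which it is the chosen chart.

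(1) Let $Z\subset U$ have codimension at least $2$. Let $\mathcal P_d\subset\mathcal O(U)$ be the space of polynomials of degree at most $d$ in the generators. Then $\dim\mathcal P_d\ge c_1d^n$, while its image in $\mathcal O(Z)$ has dimension at most $c_2d^{n-2}$. There is $e$ with $\xi\mathcal P_d\subset\mathcal P_{d+e}$ for all $d$. Put
$$W_j=\{g\in\mathcal P_d:\ g,\xi g,\dots,\xi^{j-1}g\in I_Z\}.$$
By the Leibniz rule, $W_j$ is an $F$-subspace, and $g\mapsto\xi^jg\bmod I_Z$ is $F$-linear on it. For a fixed integer $M$, the codimension of $W_{Md}$ is therefore at most
$$Md\cdot c_2(d+eMd)^{n-2}=O(d^{n-1}).$$
So for large $d$ there is a nonzero $g\in W_{Md}$. We have $g(z)\ne0$ because $z$ is generic.

At the points of $z^{-1}(Z)$ outside a small set, $t-t(v)$ is a local coordinate and the functions $\partial^j(g(z))$, $j<Md$, all vanish. There $v(g(z))\ge Md$. On the other hand $\deg g(z)\le c_3dT+o(T)$, with $c_3$ independent of $M$ and $d$. Thus $\#z^{-1}(Z)\le c_3T/M+o(T)$ for every $M$.

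(2) By (1) we may assume that $\Delta$ is prime, with equation $g$ on $U$. Suppose $g\nmid\xi g$. Off a small set, $v(g(z))\ge2$ forces $v\in z^{-1}\{g=\xi g=0\}$, and this set is small by (1). Suppose instead that $g\mid\xi g$. Then $\partial(g(z))/g(z)$ has no pole off a small set, so $g(z)$ has no zero there. ∎

We record an immediate consequence of the definition.

**(3.2)** Let $a:V\to Q$ be a morphism of smooth varieties. Let $x\in V(\mathcal K)$ be generic and integral, with $a(x)$ transverse. Then $x$ avoids every prime divisor whose image has codimension at least $2$. It also avoids every multiple component of the pullback of a prime divisor.

## 4. Abelian varieties

Let $A$ be an abelian variety of dimension $n$ over $F$, and let $0\to\mathbb G_a^n\to E\to A\to0$ be its universal vector extension. In characteristic zero [La, Thm. 2.4.1],
$$H^0(E,\mathcal O)=F,\qquad H^1(E,\mathcal O)=0.$$
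In particular no proper algebraic subgroup of $E$ surjects onto $A$, since the quotient would be a nonzero vector group.

As $H^1(E,T_E)=0$, the variety $E$ has D-structures. Any two differ by an invariant vector field. Let $\xi_0$ be the one for which $0$ is horizontal. Addition $E\times E\to E$ is compatible with $\xi_0$, because the discrepancy is a section of a trivial bundle on $E\times E$ that vanishes at the origin.

For a point $q$ over a differential field, $g\mapsto\partial(g(q))-(\xi_0g)(q)$ is a tangent vector at $q$. Let $\ell(q)$ be the corresponding invariant vector field. Then $\ell$ is additive, and $q$ is horizontal for $\xi_0+\ell(q)$. Translation by $-q$ carries this D-structure to $\xi_0$.

**Lemma 4.1.** *Every $y\in A(\mathcal K)$ has a bounded lift $p\in E(\mathcal K)$. For such a lift, $\xi=\xi_0+\ell(p)$ is defined over $F$.*

*Proof.* Trivialize $E$ over affine charts $U_\alpha$ of $A$, with $y\in U_0$. The fibre coordinates are related by $w_\alpha=w_0+c_\alpha$. Let $\gamma$ be an effective divisor of degree $2g(C)$. Since $H^1(C,\mathcal O(\gamma))=0$, there is a vector $w$ of rational functions with
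$$v\big(w+c_{\alpha(v)}(y)\big)\ge-\gamma(v)\quad\text{for all }v.$$
It has degree $O(T)$, and it defines a bounded lift $p$.

On each chart of $E$, an invariant $1$-form is a finite sum $\sum b\,dg$ with $b,g$ regular. Its value on $\ell(p)$ is $\sum b(p)\big(\partial(g(p))-(\xi_0g)(p)\big)$. This has valuation $\gtrsim0$ everywhere, so it lies in $F$. ∎

Call $y$ *nondegenerate* if it lies in no proper coset, that is, in no translate by an $F$-point of a proper abelian subvariety. For the rest of this section, fix such a $y$, with $p$ and $\xi$ as above.

**Lemma 4.2.** *Every irreducible $\xi$-invariant subvariety $Y\subsetneq E$ maps into a proper coset of $A$. In particular $p$ is generic in $E$.*

*Proof.* The last assertion follows from the first, because the closure of $p$ is invariant.

Suppose that $Y$ maps into no proper coset. Then $Y-Y$ generates a subgroup that surjects onto $A$, so it generates $E$. For large $m$ the map
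$$\sigma:Y^{2m+1}\to E,\qquad (q_0,\dots,q_{2m})\mapsto\sum_j(-1)^jq_j,$$
is therefore surjective. It is compatible with $\xi$.

Let $\Omega$ be a differential closure of $\mathcal K$. Its field of constants is $\kappa$. The fibre $\sigma^{-1}(p)$ is nonempty and invariant. The generic point of any of its components is horizontal, so by existential closedness it has a horizontal $\Omega$-point. Thus $p$ is an alternating sum of horizontal points of $Y(\Omega)$.

The stabilizer of $Y$ is a proper subgroup of $E$, so its image in $A$ is proper. Let $A'\ne0$ be the quotient of $A$ by that image, and let $\phi:E\to A'$ be the projection. We claim that $\phi(q)\in A'(F)$ for every horizontal $q\in Y(\Omega)$. This gives $\phi(p)\in A'(F)$, which contradicts nondegeneracy.

Put $J_k=\mathcal O_{E,0}/\mathfrak m^k$. For a point $q$ of $Y$, let $\gamma_k(q)$ be the image in $J_k$ of the ideal of $Y-q$, after extension of scalars. By Krull's intersection theorem, $\gamma_k(q)=\gamma_k(q')$ for all $k$ exactly when $Y-q=Y-q'$. All these conditions are constructible on $Y\times Y$. By compactness of the constructible topology, a single $k$ suffices. For this $k$, the subspace $\gamma_k(q)$ determines $\phi(q)$.

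The derivation $\xi_0$ makes $J_k$ a differential module over $F$. Let $F_1\subset\Omega$ be its Picard–Vessiot field. If $q$ is horizontal, then $Y-q$ is $\xi_0$-invariant. So $\gamma_k(q)$ is a differential submodule of $J_k\otimes\Omega$. It is spanned by horizontal vectors, and is therefore defined over $F_1$. Hence every field automorphism of $\Omega/F_1$ fixes $\phi(q)$, and $\phi(q)\in A'(F_1)$.

A Picard–Vessiot field is the function field of a torsor under a linear algebraic group [PS, Thm. 1.28]. As $F$ is algebraically closed, $F_1$ is the function field of a rational variety over $F$. Thus $A'(F_1)=A'(F)$, proving the claim. ∎

The next lemma is a weak Roth theorem with moving targets. The proof is Steinmetz's [St].

**Lemma 4.3.** *Let $\varphi\in\mathcal K\setminus F$, let $a_1,\dots,a_l\in F$, and let $\Sigma$ be small. Then*
$$\sum_{v\in\Sigma}\max_jv^+(\varphi-a_j)\le3\deg\varphi+o(T).$$

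*Proof.* Enlarge $\Sigma$ to contain the zeros and poles of $dt$ and the poles of the $a_j$. Let $W_k$ be the $\kappa$-span of the monomials of degree at most $k$ in the $a_j$. Its dimension grows polynomially. So for some $k$ there are bases $b_1,\dots,b_\mu$ of $W_k$ and $c_1,\dots,c_\nu$ of $W_{k+1}$ with $\nu\le2\mu$.

The Wronskian $w=\mathrm{Wr}(c_1,\dots,c_\nu,b_1\varphi,\dots,b_\mu\varphi)$ is nonzero because $\varphi\notin F$. It does not change when $\varphi$ is replaced by $\varphi-a_j$. By (2.1),
$$v(w)\gtrsim\mu\max_jv^+(\varphi-a_j)-\mu\, v^-(\varphi)\quad\text{on }\Sigma.$$
Off $\Sigma$ we have $v(w)\ge-(\mu+\nu)v^-(\varphi)$. At poles of $\varphi$, this follows from $w=\varphi^{\mu+\nu}\,\mathrm{Wr}(c_1/\varphi,\dots,c_\nu/\varphi,b_1,\dots,b_\mu)$. Now use $\sum_vv(w)=0$. ∎

**Proposition 4.4.**

1. *For $b\in F(E)^\times$, we have $v(b(p))\approx0$ on every small set.*
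2. *The point $p$ avoids no nonzero effective divisor of $E$.*

*Proof.* (1) Call a proper closed subscheme $Y\subset E$ *remote* if $\lambda_Y\approx0$ on every small set. This depends only on the support, and it passes to closed subsets and finite unions. On each chart $b$ is a quotient of regular functions, so it suffices to show that every $Y$ is remote.

By noetherianity, the ideals generated by $I_Y,\xi I_Y,\dots,\xi^kI_Y$ stabilize. The limit defines an invariant subscheme $Y'\subset Y$. By (2.1), $\lambda_Y\lesssim\lambda_{Y'}$ on small sets. By Lemma 4.2, it therefore suffices to treat the preimage of a proper coset. After translating and passing to a quotient of $A$, we are reduced to the following claim: if $y$ is generic in $A\neq 0$ and $\Sigma$ is small, then $\sum_{v\in\Sigma}\lambda_{\{0\}}(v)=o(T)$.

We use Siegel's device. Fix a symmetric very ample $L$. By Chevalley–Weil, $y=my_m$ with $y_m\in A(\mathcal K)$. Choose a nonconstant ratio $\varphi$ of two sections of $L$ whose denominator does not vanish on $A[m]$. Then
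$$\deg\varphi(y_m)\le m^{-2}h_L(y)+o(T).$$
Since $[m]^{-1}(0)$ is a disjoint union of reduced points, the Weil function of $y$ satisfies
$$\lambda_{\{0\}}(v)\lesssim\max_{\tau\in A[m]}v^+\big(\varphi(y_m)-\varphi(\tau)\big).$$
Lemma 4.3 bounds the sum over $\Sigma$ by $3m^{-2}h_L(y)+o(T)$. Since $m$ is arbitrary, the claim follows.

(2) Let $\Delta\ne0$ be effective. Since $E\to A$ is an affine bundle, $\mathcal O(\Delta)$ is the pullback of some $L\in\operatorname{Pic}A$. The direct image of $\mathcal O_E$ is filtered by degree, with trivial graded pieces, so $H^0(A,L)\ne0$. Also $L$ is nontrivial, because $\mathcal O(E)=F$. Hence $L^2$ is nontrivial and base point free. So there is a nonconstant $b\in F(E)$ with poles only on $\Delta$.

If $p$ avoided $\Delta$, the poles of $b(p)$ would lie in a small set. By (1) we would get $b(p)\in F$, contrary to genericity. ∎

## 5. Torus torsors and Vojta's inequality

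A *torus torsor* is a variety $Q=L_1^\times\times_A\dots\times_AL_r^\times$. Here the $L_j$ are line bundles on an abelian variety $A$, and $L^\times$ is the complement of the zero section. Every semiabelian variety is a torus torsor.

For $x\in Q(\mathcal K)$ and $m\in\mathbb Z^r$, let $x^m$ be the induced point of $L^m=\bigotimes L_j^{m_j}$. Call $x$ *nondegenerate* if:

* it is integral, and its image $y\in A(\mathcal K)$ is nondegenerate;
* for $m\neq0$, there is no nowhere vanishing section $\sigma$ of $L^m$ with $x^m=\sigma(y)$.

Rational sections of the $L_j$ give $F(Q)=F(A)(u_1,\dots,u_r)$. For $\mathbf n\in\mathbb Z^r$, let $w_{\mathbf n}$ be the valuation of $F(Q)$ defined by
$$w_{\mathbf n}\Big(\sum a_mu^m\Big)=\min\{\langle \mathbf n,m\rangle:a_m\ne0\},\qquad a_m\in F(A).$$

**Proposition 5.1.** *Let $x\in Q(\mathcal K)$ be nondegenerate.*

1. *The point $x$ is generic and transverse.*
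2. *If $b\in F(Q)$ satisfies $w_{\mathbf n}(b)\ge0$ for all $\mathbf n$, then $v(b(x))\gtrsim0$ on every small set.*
3. *The point $x$ avoids no nonzero effective divisor of $Q$.*

*Proof.* (1) Take $p$ and $\xi$ from Lemma 4.1. We extend $\xi$ to $P=E\times_AQ$ so that $z=(p,x)$ is horizontal. Fix $j$, and let $u_\alpha=g_{\alpha\beta}u_\beta$ be local fibre coordinates of $L_j$. Since $H^1(E,\mathcal O)=0$, we can write $\xi g_{\alpha\beta}/g_{\alpha\beta}=b_\alpha-b_\beta$, with $b_\alpha$ regular on $E|_{U_\alpha}$. Then
$$c=\partial(u_\alpha(x))/u_\alpha(x)-b_\alpha(p)$$
is independent of $\alpha$. Off a small set, $u_{\alpha(v)}(x)$ is a unit at $v$. Together with (2.1) and the boundedness of $p$, this gives $v(c)\gtrsim0$. So $c\in F$, and we set $\xi u_\alpha=(b_\alpha+c)u_\alpha$.

Next we show that $z$ is generic. Regard $F(E)$ as a differential subfield of $\mathcal K$, and write $u_j$ for $u_j(x)$. Then $\partial u_j/u_j\in F(E)$. If $z$ is not generic, take a shortest nontrivial relation $\sum b_mu^m=0$ over $F(E)$, scaled so that one term equals $1$. Its derivative is a shorter relation, so every term is constant. Hence $u^m\in F(E)$ for some $m\ne0$. That is, $x^m=\sigma(p)$ for a rational section $\sigma$ of $L^m$ over $E$.

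Let $\Delta_0$ and $\Delta_\infty$ be the zero and polar divisors of $\sigma$. Since $x$ is integral, $\lambda_{\Delta_0}=\lambda_{\Delta_\infty}$ off a small set. By Lemma 3.1, $p$ avoids $\Delta_0\cap\Delta_\infty$, so it avoids both divisors. They are zero by Proposition 4.4(2). Thus $\sigma$ is a trivialization. It is constant along the fibres of $E\to A$, so it descends to $A$. This contradicts nondegeneracy.

So $z$ is generic, and it is transverse by Lemma 3.1. Since $P\to Q$ is smooth and surjective, the same holds for $x$.

(2) Let $g=\sum e_m$, where $e_m=a_m(y)u^m$ and $a_m\in F(A)^\times$. The $e_m$ are linearly independent over $\kappa$, and $\partial^ke_m/e_m\in F(E)$. Their Wronskian is nonzero, so Cramer's rule gives
$$e_m=\sum_kb_{mk}\,\partial^kg,\qquad b_{mk}\in F(E).$$
By (2.1) and Proposition 4.4(1), $v(e_m)\gtrsim v(g)$ on small sets. Put $\mathbf n(v)=(v(u_j))_j$. On small sets we obtain
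$$v(g)\approx\min_mv(e_m)\approx w_{\mathbf n(v)}\Big(\sum a_mu^m\Big).$$
Apply this to the numerator and denominator of $b$.

(3) An effective divisor $\Delta$ is cut out by a section $\sigma$ of a line bundle pulled back from $A$. Decompose $\sigma=\sum\sigma_m$ under the torus action. If there is only one term, $\Delta$ comes from $A$ and Proposition 4.4(2) applies. Otherwise take $b=\sigma_m/\sigma$ with $\sigma_m\ne 0$. It is nonconstant, has poles only on $\Delta$, and satisfies the hypothesis of (2). If $x$ avoided $\Delta$, we would get $b(x)\in F$, a contradiction. ∎

**Proposition 5.2.** *Let $\overline V$ be smooth and projective over $F$, let $B+D$ be a reduced snc divisor, and put $V=\overline V\setminus B$. Let $x\in V(\mathcal K)$ be generic and integral. Suppose that $a:V\to Q$ is a morphism to a torus torsor, generically finite onto its image, with $a(x)$ nondegenerate. Then*
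$$h_{K_{\overline V}+B+D}(x)\le\#x^{-1}(D)+o(T).$$

*Proof.* By Proposition 5.1, $a$ is dominant. A basis of invariant $1$-forms of $A$, together with the $du_j/u_j$, is a basis of $\Omega_{F(Q)/F}$. Its wedge product $\omega$ is a regular, nowhere vanishing top form on $Q$. Let $\theta_1,\dots,\theta_n$ be the dual derivations.

Choose charts of $\overline V$ with étale coordinates $z_1,\dots,z_n$ in which $B+D=\{z_1\cdots z_k=0\}$. The local generator of $K_{\overline V}+B+D$ is $\omega_\alpha=z_{k+1}\cdots z_n\bigwedge dz_j/z_j$. Up to $o(T)$, the height is $\sum_v\mu(v)$, where
$$\mu(v)=v\big((a^*\omega/\omega_{\alpha(v)})(x)\big).$$

Let $R\subset V$ be the ramification divisor of $a$. Off a small set, $\mu=\lambda_R+\lambda_D$. By (3.2), $x$ avoids $R$. Also $D|_V\le a^*\Delta$ for some reduced divisor $\Delta\subset Q$, so $\lambda_D\le1$ off a small set. Hence there is a small $\Sigma$ with
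$$\sum_{v\notin\Sigma}\mu(v)\le\#x^{-1}(D).$$

It remains to show that $\mu\lesssim0$ on $\Sigma$. We have
$$\omega_\alpha/a^*\omega=z_{k+1}\cdots z_n\det(\theta_iz_j/z_j).$$
So it suffices to prove $v(g(x))\gtrsim0$ on $\Sigma$ for $g=\theta_iz/z$, where $z\in F(V)^\times$.

The derivation $\theta_i$ preserves each $F(A)u^m$. Therefore $w_{\mathbf n}(\theta_ib/b)\ge0$ for all $b\in F(Q)^\times$. This property passes to every extension of $w_{\mathbf n}$ to $F(V)$. Indeed, in residue characteristic zero, a finite extension of complete discretely valued fields is an unramified extension followed by a root of a uniformizer.

So the coefficients of the monic minimal polynomial of $g$ over $F(Q)$ satisfy the hypothesis of Proposition 5.1(2). Their values at $x$ have valuation $\gtrsim0$ on $\Sigma$. The same then holds for the root $g(x)$. ∎

## 6. The quasi-Albanese map

Call a smooth quasi-projective variety $V$ over $F$ *accessible* if it has a generic integral point $x\in V(\mathcal K)$. Connected finite étale covers of accessible varieties are accessible.

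To use topology, choose a *model*. This is a smooth complex affine variety $\mathcal M$ with $\mathbb C[\mathcal M]\subset F$, together with a smooth family $\mathcal V\to\mathcal M$ whose base change to $F$ is $V$. After shrinking $\mathcal M$, the family is a topological fibre bundle with connected fibres. Any finite amount of further data over $F$ spreads out after enlarging $\mathbb C[\mathcal M]$.

We write $\pi_1(V)$ and $H^*(V)$ for the fundamental group and rational cohomology of a very general fibre. That fibre and $V$ are base changes of one variety over a countable algebraically closed field. So their étale covers, Albanese maps and Néron–Severi groups correspond.

Let $\overline{\mathcal V}$ be an snc compactification of $\mathcal V$. The point $x$ gives curves $f:C\to\overline{\mathcal V}$ of degree $O(T)$ that meet the boundary in a small set. Each proper closed subset of $\overline{\mathcal V}$ contains almost none of these curves.

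**Lemma 6.1.** *Let $V$ be accessible, with quasi-Albanese map $a:V\to G$. Then $a$ is dominant, its general fibre $\Phi$ is connected, and the sequence*
$$\pi_1(\Phi)\to\pi_1(V)\to\pi_1(G)\to1$$
*is exact.*

*Proof.* The point $a(x)$ is nondegenerate, because $a(V)$ lies in no translate of a proper subgroup. So Proposition 5.1 applies, and $a$ is dominant.

Let $G'\to G$ be the normalization in the algebraic closure of $F(G)$ in $F(V)$. A resolution of $G'$ is accessible. By Proposition 5.2 with $D=0$ and by (2.2), every ratio of two logarithmic pluricanonical forms on it takes a value in $F$ at the generic point. Such a ratio is therefore constant, and $\bar\kappa(G')=0$. By Kawamata's theorem [Ka, Thm. 26], a normal finite cover of a semiabelian variety with $\bar\kappa=0$ is étale. The universal property of $G$ then gives $G'=G$. So $\Phi$ is connected.

Let $\Delta\subset G$ be a prime divisor. Then $a^*\Delta$ has a reduced component dominating $\Delta$. Otherwise $a(x)$ would avoid $\Delta$ by (3.2), contrary to Proposition 5.1(3). For a dominant morphism of smooth varieties with connected general fibre, this condition implies the stated exactness [No, Lemma 1.5]. ∎

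## 7. The monodromy is virtually solvable

We use three results from Hodge theory. In them, $X$ is a smooth complex quasi-projective variety with snc compactification $(\overline X,D)$, and $\mathbf G$ is a simple adjoint group.

**(H1) Spectral covers** ([CDY], construction in the proof of Theorem E). Let $\tau:\pi_1(X)\to\mathbf G(k)$ be Zariski dense, with $k$ a $p$-adic field. There are a normal finite Galois cover $\varpi:\overline Y\to\overline X$ and distinct sections $\eta_1,\dots,\eta_l$ of $\varpi^*\Omega^1_{\overline X}(\log D)$ with two properties.

* The map $\varpi$ is étale outside the zero loci of the $\eta_j-\eta_{j'}$, for $j\ne j'$.
* If $Z\to\varpi^{-1}(X)$ is a morphism from a smooth connected variety, and all $\eta_j$ pull back to the zero $1$-form, then $\tau(\pi_1(Z))$ is bounded.

**(H2) Rigid representations** ([Sim, Thm. 5], [Mo, Lemma 10.13]; see also [CDY]). Let $\rho:\pi_1(X)\to\mathbf G(\mathbb C)$ be Zariski dense, with conjugacy class open in $\mathrm{Hom}(\pi_1(X),\mathbf G)$. If the traces of $\operatorname{Ad}\rho$ are algebraic integers, then $\operatorname{Ad}\rho$ is a complex direct factor of a polarizable integral variation of Hodge structure.

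**(H3) The Griffiths bundle.** Consider a polarizable integral variation of Hodge structure on $X$ with monodromy in a neat arithmetic group. Let $\Lambda$ be the Deligne extension to $\overline X$ of the tensor product of the determinants of the steps of the Hodge filtration.

* There is $c$ with $\deg f^*\Lambda\le c\,(g(C)+\#f^{-1}(D))$ for all curves $f:C\to\overline X$ not contained in $D$ (the Arakelov inequality [Pe]).
* The period map factors through a dominant morphism to a quasi-projective variety whose function field is generated by ratios of sections of powers of $\Lambda$ [BBT, Thm. 1.1 and §6].

We also need an elementary fact: *the normalizer of a bounded Zariski-dense subgroup $\Gamma\subset\mathbf G(k)$ is bounded.* Indeed, $\operatorname{Ad}\Gamma$ contains a basis of $\operatorname{End}(\operatorname{Lie}\mathbf G)$ by Burnside's theorem, and conjugation by the normalizer keeps this basis in a bounded set.

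**Proposition 7.1.** *Let $V$ be accessible, with model $\mathcal V$. For every complex linear representation $\rho$ of $\pi_1(\mathcal V)$, the group $\rho(\pi_1(V))$ is virtually solvable.*

*Proof.* Suppose not. We may replace $\mathcal V$ by finite étale covers, lifting $x$ and enlarging $\mathbb C[\mathcal M]$. So assume that $\rho$ has connected Zariski closure. The image of $\pi_1(V)$ in $\pi_1(\mathcal V)$ is normal. Passing to a simple quotient, we obtain $\rho:\pi_1(\mathcal V)\to\mathbf G(\mathbb C)$ that is Zariski dense on $\pi_1(V)$.

The homomorphisms $\pi_1(\mathcal V)\to\mathbf G$ that are Zariski dense on $\pi_1(V)$ form a Zariski open subset $\mathcal R$ of the representation variety [AB, Prop. 8.2]. It is defined over $\overline{\mathbb Q}$.

**Case 1: all adjoint traces of all points of $\mathcal R(\overline{\mathbb Q})$ are algebraic integers.**

A nonconstant regular function takes non-integral values, so the trace functions are locally constant on $\mathcal R$. Hence $\mathcal R$ consists of finitely many conjugacy classes. They all have the same dimension, so they are closed and open in $\mathcal R$. Thus (H2) applies to $\rho$. After a finite étale cover, (H3) applies as well.

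The Arakelov inequality gives $\deg f^*\Lambda\le o(T)$. So every ratio of sections of a power of $\Lambda$ takes a value in $F$ at $x$, and is therefore constant on $V$. The period map is then constant on general fibres of $\mathcal V\to\mathcal M$. The monodromy on such a fibre is discrete and relatively compact, hence finite. This contradicts Zariski density.

**Case 2: some adjoint trace is not an algebraic integer.**

Then there is an unbounded $\tau:\pi_1(\mathcal V)\to\mathbf G(k)$, with $k$ a $p$-adic field, that is Zariski dense on $\pi_1(V)$. Take its spectral cover $\overline{\mathcal Y}\to\overline{\mathcal V}$ and a log resolution $\overline{\mathcal W}\to\overline{\mathcal Y}$. Let $\mathcal W\subset\overline{\mathcal W}$ be the preimage of $\mathcal V$.

Let $C'$ be the normalization of a component of $C\times_{\overline{\mathcal V}}\overline{\mathcal Y}$ dominating $C$. We obtain $q:C'\to C$ of bounded degree, and $f':C'\to\overline{\mathcal W}$ of degree $O(T)$. Each proper closed subset contains almost none of the curves $f'$.

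*We claim that $q$ is admissible.* The argument is Yamanoi's [Y2]. Let $\Sigma\subset C$ be the small set mapping to the boundary. Fix $\eta=\eta_j-\eta_{j'}\ne0$, and let $R\subset\mathcal W$ be an irreducible component of its zero locus, taken as in (H1). It suffices to show that $f'^{-1}(R)$ is small.

The form $f'^*\eta$ is a section of $q^*(K_C+\Sigma)$ that vanishes on $f'^{-1}(R)$. This bundle has degree $o(T)$, so we are done if $f'^*\eta\ne0$. Assume that $f'^*\eta=0$.

The logarithmic form $\eta$ comes from an invariant form on the quasi-Albanese variety of $\mathcal W$. That form vanishes on the subgroup generated by differences of points of $R$. Dividing by this subgroup and translating, we get a morphism $\phi:\mathcal W\to G'$ to a semiabelian variety, with $\phi(R)=0$ and $\eta=\phi^*\eta'$.

Let $Y$ be a projective closure of $\phi(\mathcal W)$, of dimension $n\ge1$, and let $L$ be ample on $Y$. Let $\psi$ be the analytic primitive of $\eta'$ near $0$ with $\psi(0)=0$. It is nonconstant on every branch of $Y$ at $0$. So the ideal $(\psi)+\mathfrak m^e$ has colength $O(e^{n-1})$ in $\mathcal O^{\rm an}_{Y,0}$. On the other hand, $h^0(L^d)$ grows like $d^n$. Given $M$, there are therefore $d$ and a nonzero $s\in H^0(L^d)$ whose germ lies in $(\psi)+\mathfrak m^{Md}$.

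Near each point of $f'^{-1}(R)$ we have $\psi\circ\phi\circ f'=0$. So the nonzero section $(\phi f')^*s$ vanishes there to order at least $Md$. Hence
$$\#f'^{-1}(R)\le M^{-1}\deg(\phi f')^*L .$$
The degree is $O(T)$ and $M$ is arbitrary. This proves the claim.

So $x$ lifts to a $\mathcal K$-point of a component $W$ of $\mathcal W\times_{\mathcal M}F$, and $W$ is accessible. The image of $\pi_1(W)$ has finite index in $\pi_1(V)$. Thus $\Gamma=\tau(\pi_1(W))$ is Zariski dense in $\mathbf G$, and so is $[\Gamma,\Gamma]$.

All $\eta_j$ vanish on a general fibre $\Phi$ of the quasi-Albanese map of $W$. By (H1), $\tau(\pi_1(\Phi))$ is bounded. By Lemma 6.1, it contains $[\Gamma,\Gamma]$. The fact about normalizers shows that $\Gamma$ is bounded. Hence $\tau(\pi_1(V))$ is bounded. The same fact then shows that $\tau(\pi_1(\mathcal V))$ is bounded, a contradiction. ∎

## 8. From solvable monodromy to a torus torsor

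**Proposition 8.1.** *Let $V$ be accessible. Suppose that $\pi_1(V)$ has a big complex representation $\rho$ with virtually solvable image. After replacing $V$ by a finite étale cover, there is a morphism $V\to Q$ to a torus torsor that is generically finite onto its image and takes $x$ to a nondegenerate point. If $V$ is projective, this cover is birational to an abelian variety.*

*Proof.* By Lemma 6.1, every finite étale cover of $V$ has first Betti number $b_1\le2\dim V$. Pass to a cover on which $b_1$ is maximal. Pass to a further cover so that, for $\Pi=\pi_1(V)$, the group $\rho(\Pi)$ is upper triangular, has connected Zariski closure, and has torsion-free diagonal part. These properties persist on further covers.

Let $a:V\to G$ be the quasi-Albanese map, with general fibre $\Phi$. Let $\overline V$ be an snc compactification with boundary $B$, and let $A=\operatorname{Alb}\overline V$ be the abelian quotient of $G$. Put
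$$N=\ker(\Pi\to\pi_1(G)),\qquad \mathsf H=H^1(N,\mathbb Q).$$
By Lemma 6.1, $\mathsf H\subset H^1(\Phi)$. By maximality of $b_1$, the cover of $V$ induced by an isogeny $G'\to G$ has quasi-Albanese variety $G'$. It has the same group $N$.

*Step 1: the invariant part of $\mathsf H$.* Let $H^2(G,V)$ be the cohomology of the mapping cone of $a$. Since $G$ is aspherical, the relative Hurewicz theorem identifies it with $\mathsf H^\Pi$. The inclusion $\mathsf H^\Pi\subset H^1(\Phi)$ becomes the restriction map to $H^2(\mathrm{pt},\Phi)$. Since $H^1(G)=H^1(V)$, we also have
$$H^2(G,V)=\ker\big(H^2(G)\to H^2(V)\big).$$
These maps respect mixed Hodge structures [De, III, §8.3].

Now $H^2(G)$ has weights at least $2$, and $W_2H^2(G)=H^2(A)$. The group $H^1(\Phi)$ has weights $1$ and $2$, and its weight $2$ part has type $(1,1)$. So $\mathsf H^\Pi$ is pure of type $(1,1)$. It consists of Hodge classes in $H^2(A)$, and
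$$\mathsf H^\Pi\cap W_1H^1(\Phi)=0.\tag{8.1}$$

*Step 2: we may assume $\mathsf H=\mathsf H^\Pi$.* Over a dense open subset of $G$, the space $\mathsf H$ defines a sub-local system of $R^1a_*\mathbb Q$. Its monodromy factors through the abelian group $\pi_1(G)$.

The local system $W_1$ underlies a polarizable integral variation of Hodge structure. So its connected algebraic monodromy group is semisimple [De, II, 4.2.9]. It follows that $\mathsf H\cap W_1$ has finite monodromy. So does $\mathrm{gr}^W_2$, which embeds by residues in a permutation representation.

After an isogeny of $G$, both $\mathsf H\cap W_1$ and the image of $\mathsf H$ in $\mathrm{gr}_2^W$ have trivial monodromy. Apply (8.1) on this cover. It gives $\mathsf H\cap W_1=0$, and therefore $\mathsf H=\mathsf H^\Pi$.

*Step 3: $\rho(N)$ is torsion-free and abelian.* The group $N/[\Pi,\Pi]$ is finite. So the diagonal part of $\rho(N)$ is finite, hence trivial, and $\rho(N)$ is unipotent.

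Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\rho(\Pi)$. The closure of $\rho(N)$ has Lie algebra $\mathfrak u=[\mathfrak g,\mathfrak g]$. By Step 2, $\Pi$ acts trivially on $\mathfrak u/[\mathfrak u,\mathfrak u]$, so $[\mathfrak g,\mathfrak u]\subset[\mathfrak u,\mathfrak u]$. The Jacobi identity gives
$$[\mathfrak u,\mathfrak u]\subset[\mathfrak g,[\mathfrak g,\mathfrak u]]\subset[\mathfrak g,[\mathfrak u,\mathfrak u]]\subset[\mathfrak u,[\mathfrak u,\mathfrak u]].$$
As $\mathfrak u$ is nilpotent, it is abelian. In particular $\rho$ kills every element of $N$ on which all classes in $\mathsf H$ vanish.

*Step 4: the torsor.* Let $\mathsf P$ be the group of isomorphism classes of pairs $(L,s)$, where $L\in\operatorname{Pic}A$ and $s$ trivializes the pullback of $L$ to $V$.

The map $(L,s)\mapsto\operatorname{div}s$ embeds $\mathsf P$ in the group of divisors supported on $B$. Indeed, suppose that $\operatorname{div}s=0$. Since $\overline V\to A$ is surjective, $L$ is numerically trivial. So $L$ lies in $\operatorname{Pic}^0A=\operatorname{Pic}^0\overline V$, where it is zero, and $s$ is constant.

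Choose a basis $(L_j,s_j)$ of $\mathsf P$. It defines a morphism $V\to Q=L_1^\times\times_A\dots\times_AL_r^\times$. The image of $x$ is nondegenerate by construction. The map $a$ factors through $Q$, because $G$ is itself a torus torsor over $A$.

By Step 1, each class in $\mathsf H=H^2(G,V)$ maps to a rational multiple of some $c_1(L)\in H^2(A)$ that vanishes in $H^2(V)$. A power of $L|_{\overline V}$ is then algebraically equivalent to a divisor supported on $B$. After twisting by an element of $\operatorname{Pic}^0A$, this power is trivial on $V$. So $\mathsf H$ is spanned by the relative Chern classes of pairs $(L,s)\in\mathsf P$. In $H^1(\Phi)$, these are the classes of the invertible functions $s|_\Phi$.

Let $\Psi\subset\Phi$ be the component of a fibre of $V\to Q$ through a very general point. Every $s|_\Phi$ is constant on $\Psi$. So all classes in $\mathsf H$ vanish on $\pi_1(\Psi)$. By Step 3, $\rho(\pi_1(\Psi))=1$. Since $\rho$ is big, $\Psi$ is a point.

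Finally, if $V$ is projective, then $\mathsf P=0$ and $Q=A=G$. The map is birational by Lemma 6.1. ∎

## 9. Proofs of the main results

**Proof of Theorem A.** Suppose that the theorem fails for some $\varepsilon$. Let $I$ be the directed set of pairs $(Z,c)$, with $c\in\mathbb N$ and $Z\subsetneq\mathcal X$ closed and containing $\mathcal B+\mathcal D$. Take an ultrafilter containing all final segments. For each $i=(Z,c)$, choose a counterexample $f_i:C_i\to\mathcal X$, and put $T_i=\deg f_i^*H$.

The left side of the inequality is $O(T)$, so $\delta(f_i)=o(T)$. We are therefore in the setting of §2. The $f_i$ define a point $x\in\mathcal X(\mathcal K)$ lying over the generic point of $\mathcal X$. It is integral on $\mathcal X\setminus\mathcal B$, and $\pi(x)\in\mathcal S^\circ(F)$.

Let $V$ be a resolution of the closure of $x$ in $(\mathcal X\setminus\mathcal B)_F$. Then $V$ is accessible, and it lies over the single point $\pi(x)$. A suitable model has a dominant morphism $e:\mathcal V\to\mathcal U$. This maps each general fibre of $\mathcal V\to\mathcal M$ into a fibre of $\pi$, generically finitely onto its image.

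A dominant morphism of normal varieties has image of finite index on fundamental groups. So the pullback to $\mathcal V$ of the local system in (★) is big on $V$. By Propositions 7.1 and 8.1, we may replace $V$ by a finite étale cover that has a morphism to a torus torsor as in Proposition 5.2.

After a further blow-up, compactify $V$ so that $e$ extends to $\overline V\to\mathcal X_F$ and the reduced preimage $B+D$ of $\mathcal B+\mathcal D$ is snc. Here $B=\overline V\setminus V$ is the preimage of $\mathcal B$. We claim that
$$K_{\overline V}+B+D-e^*(K_{\mathcal X}+\mathcal B+\mathcal D)\quad\text{has a nonzero section.}\tag{9.1}$$

Spread out $(\overline V,B+D)$ over $\mathcal M$. Let $\mathcal E$ be the pullback to $\overline V$ of the logarithmic cotangent bundle of the total space. There is an exact sequence
$$0\to\mathcal O^{\dim\mathcal M}\to\mathcal E\to\Omega^1_{\overline V}(\log(B+D))\to0.$$
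The map $e^*\Omega^1_{\mathcal X}(\log(\mathcal B+\mathcal D))\to\mathcal E$ is generically injective, since $\mathcal V\to\mathcal X$ is dominant. Its composite with the projection is generically surjective, since $e|_V$ is generically finite onto its image. Divide $\mathcal E$ by a general trivial subbundle of $\mathcal O^{\dim\mathcal M}$ of rank $\dim\mathcal V-\dim\mathcal X$. The map becomes a generic isomorphism, and its determinant proves (9.1).

By (9.1), (2.2) and Proposition 5.2,
$$\deg f^*(K_{\mathcal X}+\mathcal B+\mathcal D)\le h_{K_{\overline V}+B+D}(x)+o(T)\le\#f^{-1}(\mathcal D)+o(T).$$
Passing to admissible covers does not increase the normalized cardinality on the right, so this holds on the original curves. It contradicts the choice of the $f_i$. ∎

**Proof of Corollary B.** For the curve attached to $x$, the degree of $(\pi f)^*H_{\mathcal S}$ is a fixed multiple of $[K(x):K]$. Dividing Theorem A by $[K(x):K]$ gives (1). If $K_X+B$ is big, Kodaira's lemma gives $h\le c_0h_{K_X+B}+O(1)$ outside a proper closed subset. Then (2) follows from (1) with $D=0$ and $\varepsilon<1/c_0$. Part (3) follows from (2), because $d$ is bounded on $X(K')$. ∎

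**Proof of Theorem C.** Suppose that there are points $x_i\notin\mathrm{Sp}(X)$ with $h(x_i)>i\,(1+d(x_i))$. Put $C_i=C_{x_i}$ and $T_i=[K(x_i):K]\,h(x_i)$, and take a nonprincipal ultrafilter on $\mathbb N$. Then $K\subset F$. The $x_i$ define a point $x\in X(\mathcal K)$ that lies neither in $X(F)$ nor in $\mathrm{Sp}(X)$.

Let $V$ be a resolution of the closure of $x$ in $X_F$. It is projective, accessible and of positive dimension. The local system pulls back to a model of $V$, and it is big on $V$. By Propositions 7.1 and 8.1, an abelian variety over $F$ has a dominant rational map to $V$. Hence $x$ lies in $\mathrm{Sp}(X_F)$. The special set commutes with extension of the base field [XY1, Lemma 4.2], so $x$ lies in $\mathrm{Sp}(X)$. This is a contradiction. ∎
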